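# Ensemble v-representability in three dimensions and existence of the Kohn–Sham potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the ensemble $v$-representability problem of density functional theory for positive densities in three dimensions, for any number of electrons, with or without Coulomb repulsion. Let $3/2\le p<\infty$. A density of finite kinetic energy that is locally bounded above and below is the ground-state density of a potential in $L^p_{\rm loc}$ if and only if it lies in $W^{2,p}_{\rm loc}$. On the torus, Lieb's functional is consequently $C^1$ on positive $W^{2,p}$ densities for $p>3/2$. On $\mathbb R^3$, a bound on $\nabla\log n$ gives an exact criterion for representability in $L^{3/2}+L^\infty$. Every molecular bound-state density has a Kohn–Sham potential on the set where it is positive, and this potential differs from the nuclear one by a continuous function.

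## 1. Introduction

Density functional theory [2, 3] presupposes that a given density $n$ is the ground-state density of $N$ electrons in some external potential $v$. The Kohn–Sham method needs this both for interacting and for non-interacting electrons. Deciding which $n$ have this property is the *$v$-representability problem*. Levy [4] and Lieb [5] showed that pure states do not suffice, so the problem is posed for ensembles of ground states.

### 1.1 Previous results

* Lieb [5] proved that the representable densities are dense. This does not decide whether a given density is representable, and irregular densities need not be [6].
* Representability is known on lattices (Chayes, Chayes and Ruskai [7]), and after coarse-graining, regularizing or relaxing the constraint [8, 9, 10].
* The continuum problem was solved in **one dimension**, with distributional potentials, by Sutter, Penz, Ruggenthaler, van Leeuwen and Giesbertz [11] and by Carvalho Corso [12]. In September 2026, Lauritsen, Lewin and Oldenburg described the higher-dimensional case as "largely open" [13].
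* In three dimensions, a recent preprint [14] constructs a three-electron Coulomb ground-state density with **no** Kohn–Sham potential in Lieb's class $L^{3/2}+L^\infty$. As noted in [15], this does not exclude a larger class of potentials.

To my knowledge, representability was not known even for general smooth positive densities of non-interacting fermions on $\mathbb T^3$.

### 1.2 Setting

Let $M$ be $\mathbb R^3$ or $\mathbb T^3=(\mathbb R/L\mathbb Z)^3$. Let $\Omega\subset M$ be open; the main case is $\Omega=M$. Balls are denoted by $D(x,r)$. Fix $N\ge1$, a number $S\ge1$ of spin states, and an even measurable interaction with
$$0\le w(x)\le C_w(1+|x|^{-1}).$$
This includes $w=0$, the Coulomb interaction, and, after adding a constant, the periodic Coulomb interaction.

Let $\mathfrak h_N=\bigwedge^NL^2(\Omega;\mathbb C^S)$, and let $\mathcal D_N$ consist of its smooth elements with compact support in $\Omega^N$. On $\mathcal D_N$ define
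$$\mathfrak q_v[\Psi]=\int|\nabla\Psi|^2+\Big(\sum_jv(x_j)+\sum_{i<j}w(x_i-x_j)\Big)|\Psi|^2 .$$
A real function $v\in L^{3/2}_{\rm loc}(\Omega)$ is **admissible** if the form $h_v=-\Delta+v$ is bounded below on $C_c^\infty(\Omega)$. Then $\mathfrak q_v$ is bounded below and closable (Lemma 5), and its closure defines a self-adjoint operator $H_N(v)$. For $\Omega=M$ and $v\in L^{3/2}+L^\infty$ this is the usual Hamiltonian.

An *ensemble* is an operator $\Gamma\ge0$ on $\mathfrak h_N$ of trace one. Its spin-summed density is $\rho_\Gamma$. It is a *ground-state ensemble* if its range lies in the eigenspace at $\inf\sigma(H_N(v))$. We say that $v$ **represents** $n$ if some ground-state ensemble has density $n$. Lieb's functional is
$$F[n]=\inf\{\operatorname{Tr}H_N(0)\Gamma:\ \rho_\Gamma=n\}.$$
We consider the densities
$$\mathcal R(\Omega)=\Big\{n>0:\ \int n=N,\ \ \sqrt n\in H^1_0(\Omega),\ \ n,\,1/n\in L^\infty_{\rm loc}(\Omega)\Big\},$$
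and write $v_{\rm B}=\Delta\sqrt n/\sqrt n$ for the Bohm potential. If $n\in\mathcal R(\Omega)\cap W^{2,p}_{\rm loc}$ with $p\ge3/2$, then $\nabla n\in L^{2p}_{\rm loc}$, and hence $v_{\rm B}\in L^p_{\rm loc}$.

### 1.3 Results

**Theorem 1.** *Let $n\in\mathcal R(\Omega)$ and $3/2\le p<\infty$. Then $n$ is represented by an admissible $v\in L^p_{\rm loc}(\Omega)$ if and only if $n\in W^{2,p}_{\rm loc}(\Omega)$.*

*In that case there is a representing potential $v[n]=v_{\rm B}-\lambda$ with ground-state energy $0$ and the following properties.*

*(a) The function $\lambda$ is bounded below, $\lambda\in L^2_{\rm loc}$, and $\lambda n\in L^1$. It is continuous if $\nabla n\in L^q_{\rm loc}$ for some $q>3$, in particular if $p>3/2$. If $w=0$, it is smooth on every open set where $n$ is smooth.*

*(b) Every minimizer for $F[n]$ is a ground-state ensemble of $H_N(v[n])$.*

*(c) Suppose $\Omega$ is connected, $v'$ is admissible, and some minimizer for $F[n]$ is a ground-state ensemble of $H_N(v')$. Then $v'-v[n]$ is constant.*

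The criterion does not involve $w$. Thus, within $\mathcal R(\Omega)$, interacting and non-interacting representability coincide.

**Theorem 2 (torus).** *Let $\Omega=\mathbb T^3$ and $3/2\le p<\infty$. A density of mass $N$ that is bounded above and below by positive constants is represented by some $v\in L^p(\mathbb T^3)$ if and only if it lies in $W^{2,p}(\mathbb T^3)$. The potential is unique up to a constant.*

*For $p>3/2$, the functional $F$ is continuously Fréchet differentiable on $\{n\in W^{2,p}:n>0,\ \int n=N\}$, with derivative $-v[n]$.*

**Theorem 3 (Lieb's class).** *Let $n\in\mathcal R(\mathbb R^3)$ satisfy*
$$\sup_x\|\nabla\log n\|_{L^q(D(x,1))}<\infty\quad\text{for some }q>3.\tag{1}$$
*Then $n$ is represented by a potential in $L^{3/2}+L^\infty$ if and only if $v_{\rm B}\in L^{3/2}+L^\infty$. The potential is unique up to a constant and differs from $v_{\rm B}$ by a bounded continuous function.*

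For example, every finite sum $\sum_kc_ke^{-\alpha_k|x-R_k|}$ of mass $N$, with $c_k,\alpha_k>0$, is representable in Lieb's class.

**Theorem 4 (Kohn–Sham potentials of molecules).** *Let $v_{\rm ext}\in L^2(\mathbb R^3)+L^\infty(\mathbb R^3)$ be real, for instance a nuclear Coulomb potential. Let $n$ be the density of an ensemble in one eigenspace of the interacting Hamiltonian $H_N(v_{\rm ext})$.*

*Then $n$ is continuous. On $\Omega=\{n>0\}$ it is represented, for non-interacting electrons, by an admissible potential*
$$v_{\rm KS}=v_{\rm ext}+v_{\rm Hxc},\qquad v_{\rm Hxc}\in C(\Omega).$$
*If $n$ is a ground-state density, is positive everywhere and satisfies (1), then $v_{\rm Hxc}$ is bounded.*

The density in [14] is positive everywhere, so by Theorem 4 it has a Kohn–Sham potential on all of $\mathbb R^3$. By the result of [14], condition (1) cannot be dropped from the last assertion. It fails in that example because normalized translates of the density converge to a function vanishing on a plane.

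We do not prove that molecular densities have no zeros. If $n$ has zeros, the Kohn–Sham Hamiltonian of Theorem 4 is the Dirichlet realization on $\{n>0\}$.

### 1.4 Method

The starting idea is due to Méhats and Pinaud [1, Proposition 4.1 and Theorem 3.1]. They study one-body Gibbs states on a circle. They express the multiplier of the density constraint through $\Delta n$ and the local kinetic and entropy densities. This puts the multiplier in $L^1$, and they then bootstrap between this formula and the eigenvalue equation. Formulas (6) and (7) below are the many-body ground-state versions.

In three dimensions an $L^1$ bound is too weak to start the bootstrap. The main new step is an a priori $L^2$ bound (Proposition 10).

We regard the wave function, divided by $\sqrt n$, as a function of one electron's position with values in a Hilbert space, as in [16, 17]. It solves an equation of harmonic map type that contains the unbounded $(N-1)$-body Hamiltonian. The ground-state property gives a stability inequality (Lemma 9). The idea that stability forces regularity for sphere-valued maps comes from Schoen and Uhlenbeck [18], Karpukhin and Stern [19], who also use a Ginzburg–Landau approximation, and Vinokurov [20]. We do not use their theorems.

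## 2. The equation for one electron

We use the Sobolev and Hardy inequalities, and the fact that $L^{3/2}$ potentials are infinitesimally form-bounded with respect to $-\Delta$. All three hold for Hilbert-valued functions, since $|\nabla|Y||\le|\nabla Y|$. Small balls in $\mathbb T^3$ are identified with Euclidean balls.

**Lemma 5.** *Let $v$ be admissible, with $h_v\ge-\mu$ and $\mu\ge0$. Let $\chi\in C_c^\infty(\Omega)$. For every $N$ and $\Psi\in\mathcal D_N$,*
$$\sum_j\|\nabla_j(\chi(x_j)\Psi)\|^2\le C\big(\mathfrak q_v[\Psi]+N(\mu+1)\|\Psi\|^2\big).\tag{2}$$
*The form $\mathfrak q_v$ is closable.*

*Proof.* Take a real $\vartheta\in C_c^\infty(\Omega)$ equal to $\pi/2$ on $\operatorname{supp}\chi$. The IMS localization formula for $\sin\vartheta$ and $\cos\vartheta$ gives
$$h_v[\varphi\sin\vartheta]\le h_v[\varphi]+(\mu+\|\nabla\vartheta\|_\infty^2)\|\varphi\|^2 .$$
For $\psi$ supported in $\operatorname{supp}\vartheta$ we have $\|\nabla\psi\|^2\le2h_v[\psi]+C\|\psi\|^2$. These two bounds prove (2) for one particle. Summing over particles and using $w\ge0$ proves it in general.

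By (2), a form-Cauchy sequence $\Psi_k$ that tends to $0$ in $L^2$ tends to $0$ in $H^1_{\rm loc}(\Omega^N)$. Thus $\mathfrak q_v[\Phi,\Psi_k]\to0$ for all $\Phi\in\mathcal D_N$, which implies closability. ∎

Let $v$ be as in Lemma 5, and let $\Gamma=\sum_i\alpha_i|\Psi_i\rangle\langle\Psi_i|$ be an ensemble with range in $\ker H_N(v)$. Any eigenvalue can be moved to $0$ by adding a constant to $v$. Put
$$K=\ell^2(\mathbb N\times\{1,\dots,S\};\mathfrak h_{N-1}),\qquad U(x)=\big(\sqrt{N\alpha_i}\,\Psi_i(x,\sigma;\cdot)\big)_{i,\sigma}\in K .$$
We write $|\cdot|$ for the norm of $K$ and $\langle\cdot,\cdot\rangle$ for the real part of its inner product. Then $|U|^2=\rho_\Gamma$.

Set $\kappa=(N-1)\mu$, and define on $K$
$$B=H_{N-1}(v)+\kappa\ge0,\qquad W(x)=\sum_{j=2}^Nw(x-x_j)\ge0.$$
For $N=1$ we take $\mathfrak h_0=\mathbb C$ and $B=W=0$.

For $K$-valued functions write $\mathbf DY=(\nabla Y,B^{1/2}Y)$. Let
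$$\mathcal X^j=\operatorname{Dom}(1-\Delta+B)^{j/2}=H^j(\mathbb R^3;K)\cap L^2(\mathbb R^3;\operatorname{Dom}B^{j/2}),$$
and define $\mathcal X^j_{\rm loc}$ by smooth cutoffs. Equations are understood weakly, tested against compactly supported elements of $\mathcal X^1$. Hardy's inequality in $x$ gives $\|WY\|_2\le C\|Y\|_{H^1}$.

**Lemma 6.** *We have $U\in\mathcal X^1_{\rm loc}(\Omega)$ and*
$$(-\Delta+B+W)U=(\kappa-v)U.\tag{3}$$
*Locally uniformly in $x\in\Omega$,*
$$|W(x)\xi|\le C(|B^{1/2}\xi|+|\xi|),\qquad \xi\in\operatorname{Dom}B^{1/2}.\tag{4}$$
*Let $n$ be any positive function with $n\in W^{2,3/2}_{\rm loc}$ and $n,1/n\in L^\infty_{\rm loc}$ on an open subset of $\Omega$. On that subset, $u=U/\sqrt n$ lies in $\mathcal X^1_{\rm loc}$ and satisfies*
$$(-\Delta+B+W)u=\Lambda u+b\cdot\nabla u,\qquad \Lambda=\kappa+v_{\rm B}-v,\quad b=\nabla\log n.\tag{5}$$

*Proof.* Let $\Phi,\Psi$ be smooth, compactly supported and antisymmetric in the last $N-1$ variables. Viewed as functions of $x_1$, they satisfy
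$$\operatorname{Re}\mathfrak q_v[\Phi,\Psi]=\int\langle\mathbf D\Phi,\mathbf D\Psi\rangle+\langle\Phi,(W+v-\kappa)\Psi\rangle\,dx_1 .$$
Since $h_v\ge-\mu$ and $W\ge0$, the form norm of $\Psi\in\mathcal D_N$ controls $\|B^{1/2}\Psi\|_2$. By (2) it also controls $\nabla_1\Psi$, locally in $x_1$. So the identity extends to $\Psi$ in the form domain. All the $\Psi_i$ have the same form norm, so $U\in\mathcal X^1_{\rm loc}$.

Let $\mathcal A$ be the antisymmetrizer. Permutation invariance gives $\mathfrak q_v[\Phi,\Psi_i]=\mathfrak q_v[\mathcal A\Phi,\Psi_i]=0$. This proves (3) against test functions $\varphi(x)\xi$ with $\xi$ in a core for $B^{1/2}$, and hence in general by density.

To get (4), apply (2) with $N-1$ particles and $\chi=1$ near $x$, and use Hardy's inequality in each $x_j$.

For (5), put $\beta=b/2\in W^{1,3/2}_{\rm loc}\subset L^3_{\rm loc}$. Then $v_{\rm B}=\operatorname{div}\beta+|\beta|^2$, and multiplication by $n^{\pm1/2}$ preserves $\mathcal X^1_{\rm loc}$. Test (3) with $Y/\sqrt n$ and use
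$$\int\langle\nabla u+\beta u,\nabla Y-\beta Y\rangle=\int\langle\nabla u,\nabla Y\rangle-\langle b\cdot\nabla u,Y\rangle-v_{\rm B}\langle u,Y\rangle.\qquad∎$$

Testing (3) with $\varphi U$, for $\varphi\in C_c^\infty$, gives the analogue of the Méhats–Pinaud formula:
$$\tfrac12\Delta\rho_\Gamma=|\mathbf DU|^2+\langle U,WU\rangle+(v-\kappa)\rho_\Gamma.\tag{6}$$
If $n=\rho_\Gamma$ in (5), then $|u|=1$, and testing with $\varphi u$ gives
$$\Lambda=|\mathbf Du|^2+\langle u,Wu\rangle.\tag{7}$$

## 3. The bootstrap

**Lemma 7.** *Let $D$ be a ball, and let $Y$ be bounded on $D$ with $\mathbf DY\in L^2(D)$. Suppose $(-\Delta+B)Y=G$, where*
$$|G|\le g_0+g_1|\mathbf DY|,\qquad g_0\in L^p(D),\ p\ge\tfrac32,\qquad g_1\in L^q(D),\ q>3.$$
*On every smaller concentric ball, $\mathbf DY\in L^{3p/(3-p)}$ if $p<3$, and $\mathbf DY$ is bounded and continuous if $p>3$. The bounds depend only on the radii, the exponents, and $\|Y\|_\infty$, $\|\mathbf DY\|_2$, $\|g_0\|_p$, $\|g_1\|_q$.*

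*Proof.* By the spectral theorem, $(1-\Delta+B)^{-1}$ is convolution with
$$\mathcal G(x)=\frac{e^{-|x|\sqrt{1+B}}}{4\pi|x|},\qquad \|\nabla\mathcal G(x)\|+\|B^{1/2}\mathcal G(x)\|\le C|x|^{-2}e^{-|x|/2}.$$
Suppose $\mathbf DY\in L^t_{\rm loc}$ with $t\ge2$. For a cutoff $\eta$, the function $(1-\Delta+B)(\eta Y)$ lies in $L^\tau$, where $1/\tau=\max(1/p,\,1/t+1/q)<5/6$.

If $\tau<3$, the Hardy–Littlewood–Sobolev inequality gives $\mathbf D(\eta Y)\in L^{t'}$ with $1/t'=1/\tau-1/3$. If $\tau=3$, we decrease $\tau$ slightly. If $\tau>3$, the kernel bound lies in $L^{\tau/(\tau-1)}$, so $\mathbf D(\eta Y)$ is bounded. It is also continuous, because translations are continuous in $L^\tau$.

Start from $t=2$. Each step lowers $1/t$ by $1/3-1/q$ until $\tau=p$ or $\tau\ge3$. So the conclusion is reached in finitely many steps. ∎

**Proposition 8.** *Let $v$ be admissible, and let $n$ be the density of an ensemble with range in $\ker H_N(v)$. On any open subset of $\Omega$ the following hold.*

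*(i) If $n\in L^\infty_{\rm loc}$ and $v\in L^p_{\rm loc}$ with $3/2\le p<\infty$, then $n\in W^{2,p}_{\rm loc}$.*

*(ii) Suppose $n,1/n\in L^\infty_{\rm loc}$, $n\in W^{2,3/2}_{\rm loc}$, and $\nabla n\in L^q_{\rm loc}$ for some $q>3$. If $v_{\rm B}-v\in L^2_{\rm loc}$, then $v_{\rm B}-v$ is continuous. If in addition $w=0$ and $n$ is smooth, then $v$ is smooth.*

*Proof.* (i) By (3) and (4), Lemma 7 applies to $U$ with $g_0=C(1+|v|)$ and $g_1=C$. It gives $\mathbf DU\in L^{2p}_{\rm loc}$. Indeed $3p/(3-p)\ge2p$ for $3/2\le p<3$, and for $p\ge3$ we obtain every finite exponent. By (6) and (4), $\Delta n\in L^p_{\rm loc}$. Hence $n\in W^{2,p}_{\rm loc}$.

(ii) Lemma 7 applies to (5) with $g_0=\Lambda+C$ and $g_1=|b|+C$. By (7) and (4),
$$|\mathbf Du|^2\le\Lambda\le C(1+|\mathbf Du|^2).$$
Alternating between this inequality and Lemma 7, we find locally
$$\Lambda\in L^2\ \Rightarrow\ \mathbf Du\in L^6\ \Rightarrow\ \Lambda\in L^3\ \Rightarrow\ \mathbf Du\in L^8\ \Rightarrow\ \Lambda\in L^4.$$
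One more application shows that $\mathbf Du$ is continuous. In particular $u$ is continuous.

It remains to treat the last term of (7). Fix $x_0$ and put $\xi=u(x_0)$. By (4), for $x$ near $x_0$,
$$|\langle u(x),W(x)u(x)\rangle-\langle\xi,W(x)\xi\rangle|\le C|u(x)-\xi|.$$
Moreover $\langle\xi,W(x)\xi\rangle=(w*\rho_\xi)(x)$, where $\rho_\xi$ is the one-body density of $\xi$. By (2) and Sobolev's inequality, $\rho_\xi\in L^1\cap L^3_{\rm loc}(\Omega)$. The function $w$ is the sum of a bounded function and an $L^{3/2}$ function with small support. So $w*\rho_\xi$ is continuous at $x_0$, and hence so is $\Lambda$.

Finally let $w=0$ and let $n$ be smooth. Suppose $u\in\mathcal X^j_{\rm loc}$ with $j\ge1$. Then $\mathbf Du$ lies locally in $H^{j-1}\cap L^\infty$. This space is closed under products, so $\Lambda=|\mathbf Du|^2$ lies in it too. The right side of (5) is then in $\mathcal X^{j-1}_{\rm loc}$, so $u\in\mathcal X^{j+1}_{\rm loc}$. By induction $\Lambda$ is smooth. ∎

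Part (i) proves the "only if" statement of Theorem 1.

## 4. Two a priori estimates

The first estimate says that a ground-state density that does not concentrate excludes deep one-body levels. The bound involves no norm of $v$.

**Lemma 9.** *Let $\Omega$ be relatively compact in $M$ and let $v\in L^{3/2}(\Omega)$. Suppose that $H_N(v)\ge0$, and that $\Gamma$ is an ensemble of energy $0$ with*
$$\sup_x\int_{D(x,4r)}\rho_\Gamma\le\frac1{4N}.$$
*Then $h_v\ge-\mu$, where $\mu$ depends only on $M,N,C_w,r$.*

*Proof.* We may assume $N\ge2$. Put $\nu=\max(0,-\inf\sigma(h_v))<\infty$. Then $H_{N-1}(v)\ge-(N-1)\nu$.

Let $\Gamma'$ be the partial trace of $\Gamma$ over one particle. Passing from $\Gamma$ to $\Gamma'$ multiplies the one-body energy by $(N-1)/N$ and the nonnegative interaction energy by $(N-2)/N$. Therefore $\operatorname{Tr}H_{N-1}(v)\Gamma'\le0$.

Fix $x_0\in M$. On the configuration space of $N-1$ particles, put $t=\min_j\operatorname{dist}(x_j,x_0)$. Let $\vartheta(t)$ equal $0$ for $t\le2r$, equal $\pi/2$ for $t\ge4r$, and be affine in between. The functions $\Theta_0=\sin\vartheta(t)$ and $\Theta_1=\cos\vartheta(t)$ are symmetric and satisfy
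$$|\nabla\Theta_0|^2+|\nabla\Theta_1|^2\le r^{-2},\qquad \operatorname{Tr}\Theta_1^2\Gamma'\le\frac1{4N}.$$
The IMS formula gives
$$\operatorname{Tr}H_{N-1}(v)\Theta_0\Gamma'\Theta_0\le r^{-2}+\nu/4,$$
while $\operatorname{Tr}\Theta_0^2\Gamma'\ge3/4$. So there is a normalized $(N-1)$-fermion state $\Phi$ with no particle in $D(x_0,2r)$ and with energy at most $2r^{-2}+\nu/3$.

Let $\varphi\in H^1_0(\Omega)$ be normalized and supported in $D(x_0,r)$, and give it any spin. Because the supports are separated, the energy of $\varphi\wedge\Phi$ has no exchange terms. Hence
$$0\le h_v[\varphi]+2r^{-2}+\nu/3+(N-1)C_w(1+1/r).$$
Now apply the IMS formula to a quadratic partition of unity of $M$ subordinate to balls of radius $r$. This gives $h_v\ge-C-\nu/3$ with $C=C(M,N,C_w,r)$. Therefore $\nu\le3C/2$. ∎

The next proposition is the central estimate. We write $D/k$ for the ball concentric with $D$ whose radius is divided by $k$.

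**Proposition 10.** *There is an absolute constant $\delta\in(0,1)$ with the following property.*

*Let $D\subset\mathbb R^3$ be a ball of radius $r\le1$. Let $B\ge0$ be self-adjoint on a separable Hilbert space $K$. Let $W(x)\ge0$ satisfy $\|WY\|_2\le C_1\|\nabla Y\|_2$ for $Y\in H^1_0(D;K)$. Let $\varepsilon>0$ and $1\le m^2\le2$. Suppose that $u\in\mathcal X^1_{\rm loc}(D)$ satisfies $s:=|u|^2\le m^2$ and*
$$(-\Delta+B+W)u=\Lambda u+b\cdot\nabla u,\qquad \Lambda=\frac{m^2-s}{\varepsilon},\qquad\|b\|_{L^3(D)}\le\delta.$$
*Suppose also that*
$$\int\Lambda\varphi^2\le(1+\delta)\int|\nabla\varphi|^2\qquad\text{for all real }\varphi\in H^1_0(D).\tag{8}$$
*Then $\|\Lambda\|_{L^2(D/4)}\le C(r,C_1)$. The bound is independent of $\varepsilon$, $K$ and $B$.*

*Proof.* The letter $c$ denotes absolute constants, independent of $\delta$. The letter $C$ denotes constants that depend on $r$, $C_1$ and $\delta$. Note that $\Lambda\ge0$ and $\Lambda\in H^1_{\rm loc}\cap L^\infty$.

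*Step 1: first derivatives.* Test the equation with $\varphi^2u$, where $\varphi\in C_c^\infty(D)$. By (8), $W\ge0$ and $s\le2$,
$$\|\varphi\mathbf Du\|_2^2\le4\|\nabla\varphi\|_2^2+c\|\varphi\mathbf Du\|_2\big(\|\nabla\varphi\|_2+\|b\varphi\|_2\big).$$
Since $\|b\varphi\|_2\le c\|\nabla\varphi\|_2$, we obtain
$$\|\varphi\mathbf Du\|_2+\|\mathbf D(\varphi u)\|_2\le c\|\nabla\varphi\|_2.\tag{9}$$
By density, (9) holds for all $\varphi\in H^1_0(D)$. Also, (8) gives $\int_{D/2}\Lambda\le C$.

*Step 2: second derivatives.* Choose $\theta\in C_c^\infty(D/2)$ with $0\le\theta\le1$ and $\theta=1$ on $D/4$. Put $\eta=\theta^2$ and $z=\eta u$. Then
$$(-\Delta+B)z=\Lambda z+G,\qquad G=b\cdot\nabla z+G_0,\tag{10}$$
where
$$G_0=-(b\cdot\nabla\eta)u-2\nabla\eta\cdot\nabla u-(\Delta\eta)u-Wz.$$
By Step 1, $\|G_0\|_2\le C$.

Extend $b$ by zero. The operator $b\cdot\nabla$ has norm at most $c\delta$ both from $\mathcal X^1$ to its dual and from $\mathcal X^2$ to $L^2$. For small $\delta$, the operator $1-\Delta+B-b\cdot\nabla$ is therefore invertible between both pairs of spaces. Since $(1+\Lambda)z+G_0\in L^2$, it follows that $z\in\mathcal X^2$.

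Put $X=\|(-\Delta+B)z\|_2$. The Fourier transform, the inequality $B\ge0$ and Sobolev's inequality give
$$\|\Delta z\|_2^2\le\sum_i\|\mathbf D\partial_iz\|_2^2\le X^2,\qquad \|G\|_2\le c\delta X+C.$$
Define
$$P=m^2\Lambda-\tfrac\varepsilon2\Lambda^2=\tfrac12(m^2+s)\Lambda,\qquad R=\|\eta P\|_2<\infty.$$
Then
$$\nabla P=s\nabla\Lambda,\qquad \Lambda/2\le P\le2\Lambda.$$
It therefore suffices to bound $R$. From (10), $X\le cR+c\delta X+C$. So, for small $\delta$,
$$X\le cR+C,\qquad \|G\|_2\le c\delta R+C.\tag{11}$$

*Step 3: the derivatives of $z$ are almost null vectors of a nonnegative form.* On elements of $\mathcal X^1$ supported in $D$, define
$$Q_0[Y,Y']=\int\langle\mathbf DY,\mathbf DY'\rangle-\Lambda\langle Y,Y'\rangle,\qquad Q[Y,Y']=Q_0[Y,Y']+\delta\int\langle\nabla Y,\nabla Y'\rangle .$$
Applying (8) to $|Y|$ shows that $Q\ge0$. Since $\Lambda z\in H^1$, we may differentiate (10). This gives
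$$Q_0[\partial_iz,Y]=\int\partial_i\Lambda\,\langle z,Y\rangle-\int\langle G,\partial_iY\rangle.\tag{12}$$
Take $Y=\partial_iz$ and sum over $i$. Because $\nabla s=-\varepsilon\nabla\Lambda$, the first term on the right becomes
$$\frac12\int\nabla\Lambda\cdot\nabla(\eta^2s)=-\frac\varepsilon2\int\eta^2|\nabla\Lambda|^2-\frac12\int P\,\Delta(\eta^2)\le C.$$
Using (11) and Young's inequality, we conclude that
$$\sum_iQ[\partial_iz,\partial_iz]\le C+\|G\|_2X+\delta X^2\le c\delta R^2+C.\tag{13}$$

*Step 4: duality.* Let $\psi$ be the Newtonian potential with $\Delta\psi=\eta P$. Then $\|\nabla^2\psi\|_2=R$ and $\|\nabla\psi\|_6\le cR$. Choose $\zeta\in C_c^\infty(D)$ with $0\le\zeta\le1$, $\zeta=1$ on $D/2$, and $\|\nabla\zeta\|_3\le c$. The vector field $y=\zeta\nabla\psi$ satisfies
$$\operatorname{div}y=\eta P\ \text{ on }D/2,\qquad \|\nabla y\|_2+\|y\|_6\le cR.$$
Put $Y_i=y_iu$. By (9), $\|\mathbf DY_i\|_2\le cR$. Since $\Lambda\ge0$, it follows that $Q[Y_i,Y_i]\le cR^2$.

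Insert $Y_i$ in (12) and sum over $i$. The first term on the right is
$$\int\eta\,s\,y\cdot\nabla\Lambda=\int\eta\,y\cdot\nabla P=-R^2-\int P\,y\cdot\nabla\eta .$$
Since $|\nabla\eta|\le C\eta^{1/3}$, Hölder's inequality gives
$$\Big|\int P\,y\cdot\nabla\eta\Big|\le C\|y\|_6\,\|\eta P\|_2^{1/3}\,\|P\|_{L^1(D/2)}^{2/3}\le CR^{4/3}.$$
Consequently
$$R^2\le\Big|\sum_iQ[\partial_iz,Y_i]\Big|+c(\delta X+\|G\|_2)R+CR^{4/3}.$$
Apply the Cauchy–Schwarz inequality for $Q$, together with (11) and (13):
$$R^2\le c\sqrt\delta\,R^2+C(R+R^{4/3}).$$
Fix $\delta$ so small that Step 2 applies and $c\sqrt\delta\le1/2$. Then $R\le C$. ∎

## 5. Construction of the potential

We now prove the rest of Theorem 1. Let $n\in\mathcal R(\Omega)\cap W^{2,3/2}_{\rm loc}$. Put $a=\sqrt n$ and $\beta=\nabla a/a$, so that $\int|\beta|^2n=\|\nabla a\|_2^2<\infty$. Define
$$\mathcal E[\Psi]=\sum_j\|(\nabla_j-\beta(x_j))\Psi\|^2+\int\sum_{i<j}w(x_i-x_j)|\Psi|^2\ \ge0,$$
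and extend $\mathcal E$ linearly to ensembles. On $H^1$ functions with compact support in $\Omega^N$, we have $\mathcal E=\mathfrak q_{v_{\rm B}}$.

We use two standard facts from [5]; see also [22, §2].

* **(A)** There is a normalized antisymmetric $\Psi^0\in H^1(M^N)$ with density $n$, extended by zero. One takes the Slater determinant of the orbitals $\sqrt{n/N}\,e^{ij\phi(x^1)}$, $j=1,\dots,N$, where $\phi(t)=\frac{2\pi}N\int_{x^1<t}n$. This also works on the torus.
* **(B)** Suppose a sequence of ensembles has bounded kinetic energy and densities bounded by one integrable function. Then a subsequence converges in trace norm. The densities converge in $L^1$, and the kinetic and interaction energies are lower semicontinuous.

**Lemma 11.** *There are $\chi_k\in C_c^\infty(\Omega)$ with $0\le\chi_k\le1$, $\chi_k\to1$ a.e., and $\int n|\nabla\chi_k|^2\to0$. Put $\Theta_k=\prod_j\chi_k(x_j)$. If $\Psi\in H^1(\Omega^N)$ is antisymmetric and $\rho_\Psi\le Cn$, then $\Theta_k\Psi\to\Psi$ in $H^1$.*

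*Proof.* Take real $\varphi_k\in C_c^\infty(\Omega)$ converging to $a$ in $H^1$ and a.e. Then $\psi_k=\min(\varphi_k^+,a)$ converges to $a$ in the same senses. The function $\chi_k=\psi_k/a$ has compact support, and
$$a\nabla\chi_k=\nabla\psi_k-\chi_k\nabla a\to0\quad\text{in }L^2.$$
Now mollify and pass to a subsequence. The last assertion follows from $\|\Psi\nabla\Theta_k\|^2\le\int\rho_\Psi|\nabla\chi_k|^2$. ∎

### Step 1. The penalized problem

Choose increasing open sets $\Omega_k\Subset\Omega$ that exhaust $\Omega$, with $\operatorname{supp}\chi_k\subset\Omega_k$. Let $\rho^0_k$ be the density of $\Theta_k\Psi^0/\|\Theta_k\Psi^0\|$. We consider only large $k$. Then $\rho_k^0\le2n$ and $\rho^0_k\to n$ in $L^1$, so
$$\varepsilon_k:=\frac1k+\int_\Omega\frac{(\rho_k^0-n)^2}n\to0.$$
Among ensembles on $\Omega_k$ with Dirichlet conditions, minimize
$$J_k(\Gamma)=\mathcal E(\Gamma)+\frac1{2\varepsilon_k}\int_\Omega\frac{(\rho_\Gamma-n)^2}n .$$
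The trial state above shows that $\inf J_k\le C$.

On $\Omega_k$, the operator $H_N(v_{\rm B})$ is nonnegative, has form domain $H^1_0$, and has compact resolvent. So the sublevel sets of $\mathcal E$ are compact in trace norm. The penalty is lower semicontinuous by Fatou's lemma. Hence there is a minimizer $\Gamma_k$.

Put $\rho_k=\rho_{\Gamma_k}$ and $s_k=\rho_k/n$, both extended by zero to $\Omega$. Then $\int(s_k-1)^2n\le C\varepsilon_k$, so $\rho_k\to n$ in $L^1$.

Densities of finite kinetic energy lie in $L^3$. So we may differentiate $J_k$ along the segment from $\Gamma_k$ to any ensemble of finite energy. This shows that $\Gamma_k$ is a ground-state ensemble on $\Omega_k$ for the potential $v_{\rm B}+(s_k-1)/\varepsilon_k$. Call its energy $Ne_k$. Since $\int(s_k-1)n=0$,
$$Ne_k=\mathcal E(\Gamma_k)+\frac1{\varepsilon_k}\int(s_k-1)^2n\in[0,C].$$
Define
$$\lambda_k=e_k+\frac{1-s_k}{\varepsilon_k},\qquad v_k=v_{\rm B}-\lambda_k .$$
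On $\Omega_k$ we have $H_N(v_k)\ge0$, and $\Gamma_k$ has energy $0$. Moreover,
$$\int_\Omega\lambda_kn=Ne_k\le C.\tag{14}$$

### Step 2. Uniform bounds

Choose $r_0>0$ with $\sup_x\int_{D(x,4r_0)}n\le1/(8N)$. For large $k$, Lemma 9 gives
$$h_{v_k}\ge-\mu\quad\text{on }H^1_0(\Omega_k),\qquad \mu=\mu(M,N,C_w,r_0).\tag{15}$$
Put $\kappa=(N-1)\mu$ and apply Lemma 6 to $\Gamma_k$ on $\Omega_k$. The function $u_k=U_k/a$ has $|u_k|^2=s_k$ and solves (5) with
$$\Lambda_k=\lambda_k+\kappa=\frac{m_k^2-s_k}{\varepsilon_k},\qquad m_k^2=1+\varepsilon_k(e_k+\kappa)\in[1,2].$$

We claim that $s_k\le m_k^2$. On $\Omega_k$, the density $n$ is bounded above and below, $b$ and $\Lambda_k$ lie in $L^3$, and $u_k\in H^1_0(\Omega_k;K)$ with $B^{1/2}u_k\in L^2$. By density we may therefore test (5) with $n\omega u_k$, where $\omega=(1-m_k/|u_k|)_+$. This gives
$$\int n\Big(\langle\nabla u_k,\nabla(\omega u_k)\rangle+\omega|B^{1/2}u_k|^2+\omega\langle u_k,Wu_k\rangle\Big)=\int n\,\omega\,\Lambda_ks_k.$$
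The left side is nonnegative, because $\omega$ is a nonnegative nondecreasing function of $|u_k|$. The integrand on the right is negative where $s_k>m_k^2$ and zero elsewhere. This proves the claim. Hence
$$\rho_k\le2n,\qquad\lambda_k\ge-\kappa\quad\text{on }\Omega.\tag{16}$$

Now let $D=D(x_0,r)\Subset\Omega$. For large $k$ and $\varphi\in H^1_0(D)$, inequality (15) and the Sobolev and Poincaré inequalities give
$$\int\Lambda_k\varphi^2\le\|(\nabla-\beta)\varphi\|_2^2+N\mu\|\varphi\|_2^2\le\Big((1+c\|\beta\|_{L^3(D)})^2+N\mu r^2\Big)\|\nabla\varphi\|_2^2 .$$
Choose $r$, independently of $k$, so small that the bracket is at most $1+\delta$ and $\|b\|_{L^3(D)}\le\delta$. Proposition 10 then yields
$$\|\Lambda_k\|_{L^2(D/4)}\le C(M,N,C_w,r).\tag{17}$$

### Step 3. The limit

By (17), a subsequence of $\lambda_k$ converges weakly in $L^2_{\rm loc}(\Omega)$ to some $\lambda$. By (16), $\lambda\ge-\kappa$. By (14) and (16), the integral of $(\lambda+\kappa)n$ over any compact set is at most $C$. So $\lambda n\in L^1(\Omega)$.

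Put $v=v_{\rm B}-\lambda$. Passing to the limit on fixed test functions gives $h_v\ge-\mu$ and $\mathfrak q_v\ge0$. Thus $v$ is admissible and $H_N(v)\ge0$.

Let $\Psi\in H^1(\Omega^N)$ be antisymmetric with $\rho_\Psi\le Cn$. By mollification, each $\Theta_k\Psi$ lies in the form domain of $H_N(v)$. By Lemma 11 and dominated convergence, $\Theta_k\Psi\to\Psi$ both in $H^1$ and in $L^2$ with weight $\sum_j(|\beta|^2+|\lambda|)(x_j)$. Hence
$$\Psi\text{ lies in the form domain of }H_N(v),\qquad \mathfrak q_v[\Psi]=\mathcal E[\Psi]-\int\lambda\rho_\Psi.\tag{18}$$

The kinetic energy of $\Gamma_k$ is at most $2\mathcal E(\Gamma_k)+2\int|\beta|^2\rho_k$, which is bounded by (16). By (B), a subsequence converges in trace norm to an ensemble $\Gamma$ with density $n$ and finite kinetic energy.

Fix $\xi\in\mathfrak h_N$ and $\Phi\in\mathcal D_N$. For large $k$ we have $\mathfrak q_{v_k}[\Phi,\Gamma_k\xi]=0$. The vectors $\Gamma_k\xi$ converge to $\Gamma\xi$ strongly in $L^2$ and weakly in $H^1$. Also $\lambda_k(x_j)\Phi\rightharpoonup\lambda(x_j)\Phi$ in $L^2$. Therefore $\mathfrak q_v[\Phi,\Gamma\xi]=0$.

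An eigenvector of $\Gamma$ with eigenvalue $\alpha>0$ has density at most $n/\alpha$. By (18) it lies in the form domain, and by the last identity it lies in $\ker H_N(v)$. So $\Gamma$ is a ground-state ensemble, and **$v=:v[n]$ represents $n$.**

### Step 4. Properties (a)–(c)

(a) This follows from Step 3 and Proposition 8(ii). In particular $v\in L^p_{\rm loc}$ whenever $n\in W^{2,p}_{\rm loc}$: for $p=3/2$ use $\lambda\in L^2_{\rm loc}$, and for $p>3/2$ use continuity of $\lambda$.

(b) Let $\Gamma'$ have density $n$ and finite kinetic energy. Apply (18) to its eigenvectors and expand the squares in $\mathcal E$. This gives
$$0\le\operatorname{Tr}H_N(v)\Gamma'=\operatorname{Tr}H_N(0)\Gamma'-\|\nabla a\|_2^2-\int\lambda n .$$
Equality holds for $\Gamma'=\Gamma$. So $\Gamma'$ is a minimizer for $F[n]$ exactly when it is a ground-state ensemble of $H_N(v)$.

(c) Uniqueness under positivity of the density goes back to Lammert [21]. Here is a proof in our setting.

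Shift $v'$ so that its ground-state energy is $0$, and put $g=v'-v$. By (b), the given minimizer is a ground-state ensemble for both potentials. Subtracting the two Schrödinger equations gives $\sum_jg(x_j)\Psi_i=0$ a.e.

Thus, for a.e. $x$, the unit vector $u(x)$ is an eigenvector of the multiplication operator $\sum_{j\ge2}g(x_j)$ on $K$, with eigenvalue $-g(x)$. Since $K$ is separable, this operator has countably many eigenvalues. So $g$ equals some constant $\gamma$ on a set of positive measure.

Let $\Pi$ be the eigenprojection for $-\gamma$. Then $|\Pi u|=\mathbf 1_{\{g=\gamma\}}$ lies in $H^1_{\rm loc}(\Omega)$. Since $\Omega$ is connected, $g=\gamma$ a.e. This completes the proof of Theorem 1. ∎

## 6. Proofs of Theorems 2–4

Let $\Omega=M$, and suppose $v'\in L^{3/2}+L^\infty$ represents $n\in\mathcal R(M)$. The form domain is then $H^1$, so the representing ensemble is a minimizer for $F[n]$. By Theorem 1,
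$$n\in W^{2,3/2}_{\rm loc}\quad\text{and}\quad v'=v[n]+\text{const}.\tag{19}$$

**Lemma 12.** *Let $n\in\mathcal R(M)\cap W^{2,3/2}_{\rm loc}$ satisfy (1). Then $\|\lambda\|_\infty$ is bounded in terms of $M$, $N$, $C_w$, $q$, the supremum in (1), and the radius $r_0$ of Section 5.*

*Proof.* By Hölder's inequality, $\|b\|_{L^3(D(x,r))}\le Cr^{1-3/q}$. So the radius in (17) can be chosen independently of the centre, and $\lambda$ is bounded in $L^2$ on unit balls, uniformly.

We have $h_v[\psi]=\|(\nabla-\beta)\psi\|^2-\int\lambda|\psi|^2$. The uniform local bounds on $\beta$ in $L^q$ and on $\lambda$ in $L^2$ therefore give $\|\nabla\psi\|^2\le2h_v[\psi]+C\|\psi\|^2$ for $\psi$ supported in any unit ball. By the proofs of Lemmas 5 and 6, the constant in (4) is then uniform in $x$.

By (7), $\mathbf Du$ is also uniformly bounded in $L^2$ on unit balls. Thus the three applications of Lemma 7 in Proposition 8(ii) have uniform constants. They bound $\Lambda$ in $L^\infty(M)$. ∎

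**Proof of Theorem 3.** Suppose $v_{\rm B}\in L^{3/2}+L^\infty$. Then $\Delta\sqrt n\in L^{3/2}_{\rm loc}$. So $\sqrt n$, and hence $n$, lies in $W^{2,3/2}_{\rm loc}$. By Theorem 1 and Lemma 12, $v[n]=v_{\rm B}-\lambda$ represents $n$, with $\lambda$ bounded and continuous. The converse and the uniqueness statement follow from (19) and Lemma 12. ∎

**Proof of Theorem 2.** Either of the two conditions implies $n\in\mathcal R(\mathbb T^3)$. So the equivalence and the uniqueness follow from Theorem 1 and (19).

Let $p>3/2$, and let $n_j\to n$ in $W^{2,p}$, where all these densities are positive and have mass $N$. Then $n_j\to n$ uniformly and $\nabla n_j\to\nabla n$ in $L^{2p}$. So the Bohm potentials converge in $L^p$. By Lemma 12 with $q=2p$, the sequence $v[n_j]$ is bounded in $L^p$.

Let $v'$ be the weak limit of a subsequence. Then $H_N(v')\ge0$. Moreover $F[n_j]=-\int v[n_j]n_j$ converges to $-\int v'n$ along this subsequence. By (B), $F[n]+\int v'n\le0$. Hence a minimizer for $F[n]$ is a ground-state ensemble of $H_N(v')$ with energy $0$, and Theorem 1(c) gives $v'=v[n]$.

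It follows that $v[n_j]\rightharpoonup v[n]$ in $L^p$. The embedding $W^{2,p}\subset C(\mathbb T^3)$ is compact, so the convergence holds in the norm of $(W^{2,p})^*$. Finally, the variational principle gives
$$-\int v[n](n'-n)\le F[n']-F[n]\le-\int v[n'](n'-n).$$
Together with the continuity of $n\mapsto v[n]$, this proves that $F$ is $C^1$ with derivative $-v[n]$. ∎

**Proof of Theorem 4.** Add a constant to $v_{\rm ext}$ so that the eigenvalue is $0$. By the Kato–Rellich theorem, the operator domain is the antisymmetric part of $H^2$. Hence $U\in H^2(\mathbb R^3;K)$. Since $H^2\subset L^\infty\cap W^{1,4}$, we get $n=|U|^2\in H^2(\mathbb R^3)$. In particular $n$ is continuous and tends to $0$ at infinity.

For $t>0$, the function $(\sqrt n-t)_+$ has compact support in $\Omega=\{n>0\}$. As $t\downarrow0$, it converges to $\sqrt n$ in $H^1$. So $n\in\mathcal R(\Omega)\cap W^{2,2}_{\rm loc}$. Theorem 1, applied with $w=0$, gives a representing potential $v_{\rm KS}$ for which $v_{\rm B}-v_{\rm KS}$ is continuous on $\Omega$.

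Next apply Proposition 8(ii) to the interacting system, on the open subset $\Omega$ of $\mathbb R^3$. Its hypotheses hold because $\nabla n\in L^6$ and $v_{\rm B}-v_{\rm ext}\in L^2_{\rm loc}(\Omega)$. So $v_{\rm B}-v_{\rm ext}$ is continuous on $\Omega$. Subtracting, $v_{\rm Hxc}=v_{\rm KS}-v_{\rm ext}$ is continuous on $\Omega$.

If $n$ is a positive ground-state density satisfying (1), then both $v_{\rm B}-v_{\rm KS}$ and $v_{\rm B}-v_{\rm ext}$ are bounded, by Lemma 12 and (19). ∎
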